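\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremB*}{Theorem B}
\newtheorem*{corollaryC*}{Corollary C}
\newtheorem*{theoremD*}{Theorem D}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Compacts}{\mathfrak{K}}
\newcommand{\CAT}{\operatorname{CAT}}
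\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Baum--Connes Conjecture for Non-Proper Actions]{The Baum--Connes Conjecture for Non-Proper Actions on CAT(0)-Cubical Spaces and Hilbert Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a second countable, locally compact group acting on a CAT(0)-cubical space satisfies the Baum--Connes conjecture with coefficients if and only if the stabilizers of the cubes do. The action need not be proper or cocompact, and the space need not be locally finite or finite-dimensional. We deduce this from an extension of the Higson--Kasparov theorem to actions on Hilbert space that are not metrically proper. The conjecture follows for all countable groups of piecewise projective transformations of the circle, and for all countable groups $F/[R,R]$ with $F$ free. For maximal crossed products we show that the analogous statement about point stabilizers in Hilbert space is false.
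\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable, locally compact group and let $A$ be a separable $G$-$C^*$-algebra. One says that $G$ satisfies the \emph{Baum--Connes conjecture for $A$} if the assembly map
\begin{equation}\label{eq-assembly}
K_*^G(\underline{E}G;A)\longrightarrow K_*(A\rtimes_r G)
\end{equation}
of \cite{BCH94} is an isomorphism, and the \emph{conjecture with coefficients} if this is so for every $A$. Replacing the reduced crossed product by the maximal one gives the \emph{maximal version} of each statement. The conjecture with coefficients fails for some groups \cite{HLS02}, and a counterexample with $A=\C$ has recently appeared \cite{OAI26}. So one would like to know which geometric hypotheses imply it. Two answers are classical.

\begin{theorem*}[Higson, Kasparov \cite{HK01}]
If $G$ is a-T-menable, that is, if it has a metrically proper affine isometric action on a Hilbert space, then $G$ satisfies the conjecture with coefficients and its maximal version.
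\end{theorem*}

\begin{theorem*}[Oyono-Oyono \cite{Oyo01}, after Pimsner \cite{Pim86}]
A countable group acting on an oriented tree satisfies the conjecture with coefficients if and only if all the vertex stabilizers do.
\end{theorem*}

Brodzki, Guentner, Higson and Nishikawa \cite{BGHN21} gave a geometric proof of the conjecture with coefficients for groups acting properly and cocompactly on $\CAT(0)$-cubical spaces of bounded geometry. As they point out, those groups are a-T-menable. We shall remove all three of their hypotheses, and so extend the second theorem above from trees to all $\CAT(0)$-cubical spaces.

\begin{theoremA*}
Let a second countable, locally compact group $G$ act by automorphisms, with open vertex stabilizers, on an arbitrary $\CAT(0)$-cubical space.
\begin{enumerate}[\rm (i)]
\item The group $G$ satisfies the Baum--Connes conjecture with coefficients if and only if the setwise stabilizer of every cube does.
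\item If all finite intersections of cube stabilizers satisfy the conjecture for a given $G$-$C^*$-algebra $A$, then so does $G$.
\end{enumerate}
Both assertions also hold for the maximal version.
\end{theoremA*}

As far as we know this is new even in finite dimensions. In infinite dimensions it goes beyond the Higson--Kasparov theorem even for free actions, which need not be metrically proper.

We shall obtain Theorem~A from a statement about Hilbert space. For an isometric action of $G$ on a Hilbert space $H$, write
\[
S(x,\delta)=\{\,g\in G : \|gx-x\|<\delta\,\}.
\]
The action is metrically proper when these sets are relatively compact for all \emph{large} $\delta$. It turns out that only \emph{small} $\delta$ matter, and that no uniformity in $x$ is needed.

\begin{theoremB*}
Let a second countable, locally compact group $G$ act continuously by affine isometries on a separable real Hilbert space $H$. Let $\cL$ be a family of open subgroups, possibly empty, that is closed under conjugation and pairwise intersection. Assume that for every $x\in H$ there is $\delta>0$ such that $S(x,\delta)$ is relatively compact or is contained in a member of $\cL$. If every member of $\cL$ satisfies the Baum--Connes conjecture for a $G$-$C^*$-algebra $A$, then so does $G$. The same holds for the maximal version.
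\end{theoremB*}

When $\cL$ is empty, this is the Higson--Kasparov theorem with metric properness weakened to properness in the topological sense. Here are two applications.

\begin{corollaryC*}
The following groups satisfy the Baum--Connes conjecture with coefficients and its maximal version:
\begin{enumerate}[\rm (i)]
\item every countable group of piecewise projective transformations of the circle, continuous or not;
\item the group $F/[R,R]$, for every countable free group $F$ and every normal subgroup $R$.
\end{enumerate}
\end{corollaryC*}

Part (i) covers all countable groups of interval exchanges or of piecewise linear homeomorphisms of the circle, the countable subgroups of Monod's groups \cite{Mon13}, and the Lodha--Moore group \cite{LM16}. In part (ii) nothing is assumed about $F/R$. Thus every countable group is the quotient, by an abelian normal subgroup, of a group that satisfies the conjecture with coefficients.

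It is natural to hope that in Theorem~B, as in Theorem~A, a hypothesis on the stabilizers of points would be enough. This would carry Theorem~A over from hyperplanes to measured walls. For the maximal version we shall show that it is false.

\begin{theoremD*}
There is a countable group $G$ with an affine isometric action on a Hilbert space, arising from the measured walls of hyperbolic $4$-space, such that every point stabilizer is a-T-menable, and yet the map $K_0(C^*_{\max}(G))\to K_0(C^*_r(G))$ is not injective and the maximal assembly map for $A=\C$ is not surjective.
\end{theoremD*}

We leave two matters unresolved. We do not know whether a hypothesis on point stabilizers suffices for the reduced version; if it did, the conjecture with coefficients would follow for the higher rank lattice of Theorem~D. And although Theorem~A gives $K_*(A\rtimes_{\max}G)\cong K_*(A\rtimes_rG)$ when the cube stabilizers are a-T-menable, we do not prove that $G$ is then $K$-amenable.

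Let us explain the idea behind Theorem~B. The Bott element of Higson and Kasparov is almost invariant because it is spread over a very large ball in $H$, and this is why they need to control large balls. We shall deform the ball into an ellipsoid whose axes tend to zero, but so slowly that almost invariance survives. The ellipsoid is \emph{compact}, so finitely many small balls cover it, and a Mayer--Vietoris argument reduces the problem to those. Since $G$ need not be exact, that argument takes place in a quotient of two crossed products.

The analytic framework is adapted from \cite{HKT98,HK01}. In particular the weighted Bott--Dirac operator, its semiclassical limit and the homotopy that shrinks the cocycle come from there; weights play a similar role in \cite{BGHN21}. Generating the algebra of a Hilbert space by Bott homomorphisms follows Gong, Wu and Yu \cite{GWY21}, and cutting that algebra along open sets goes back to Yu \cite{Yu00}. The main new step is the compression of the Bott element in Theorem~\ref{thm-compress}.

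Section~2 contains background and states the vanishing theorem on which everything rests. In Section~3 we prove the estimates that we need for the Bott--Dirac operator, and in Section~4 we compress the Bott element. Theorems~A and~B are proved in Section~5, and Corollary~C and Theorem~D in Section~6.

\section{The Localization Method}

Throughout, $G$-algebras are separable $G$-$C^*$-algebras and tensor products are minimal. Until the end of Section~5 the symbol $\rtimes$ denotes either the reduced or the maximal crossed product. The choice is fixed, and ``the conjecture'' means the corresponding version. We begin with two known results.

\begin{theorem}[See {\cite[Sections 2, 4, 5 and 10.1]{MN06}}]\label{thm-MN}
\leavevmode
\begin{enumerate}[\rm (i)]
\item The category $KK^G$ is triangulated and has countable direct sums. Tensor products and restriction to closed subgroups preserve exact triangles and sums. The functor $K_*(\,\cdot\rtimes G)$ is homological, and it takes the homotopy colimit of a sequence to the direct limit.
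\item There is a $G$-algebra $N$ such that a closed subgroup $L$ satisfies the conjecture for an $L$-algebra $A$ if and only if $K_*((A\otimes N)\rtimes L)=0$.
\end{enumerate}
\end{theorem}

Here $N$ is the cone of the Dirac morphism. The same $N$ serves for both versions, because the two crossed products have the same $K$-theory on the localizing subcategory generated by compactly induced algebras. If $L$ is open and $D$ is an $L$-algebra, then $(D\otimes N)\rtimes L$ is Morita equivalent to $(\Ind_L^GD\otimes N)\rtimes G$. So the conjecture with coefficients passes to open subgroups.

A $G$-algebra is \emph{proper} if it carries a nondegenerate, equivariant, central action of $C_0(U)$ for some locally compact proper $G$-space $U$. Its maximal and reduced crossed products then coincide.

\begin{theorem}[See \cite{CEM01}]\label{thm-proper}
The group $G$ satisfies the conjecture for every proper $G$-algebra.
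\end{theorem}

\begin{definition}\label{def-negligible}
Let $B$ be a $G$-algebra. A subset $S\subseteq G$ is \emph{$B$-negligible} if one of the following holds:
\begin{enumerate}[\rm (a)]
\item $S$ lies in an open subgroup $L$ such that $K_*((B\otimes D)\rtimes L)=0$ for every $L$-algebra $D$; or
\item $S$ is relatively compact, and $K_*((B\otimes D)\rtimes G)=0$ for every proper $G$-algebra $D$.
\end{enumerate}
\end{definition}

Most of the paper is devoted to the following result.

\begin{theorem}\label{thm-vanishing}
Let $G$ act continuously by affine isometries on a separable real Hilbert space $H$, and let $B$ be a $G$-algebra. If for every $x\in H$ some $S(x,\delta)$ with $\delta>0$ is $B$-negligible, then $K_*(B\rtimes G)=0$.
\end{theorem}

We shall prove it one $K$-theory class at a time, by multiplying the class with almost invariant unitaries. Fix a projection $p\in M_k((B\rtimes G)^+)$, with scalar part $p_0\in M_k(\C)$. Choose $a\in C_c(G,M_k(B))$ with $\|p-p_0-a\|\le 1/16$, and put
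\begin{equation}\label{eq-sigma-eta}
\Sigma=\operatorname{supp}(a),\qquad \eta=\frac{1}{8(1+\|a\|_1)} .
\end{equation}

\begin{definition}\label{def-z}
Let $D$ be a $G$-algebra. A unitary $w\in 1+D$ is \emph{almost invariant} if $\|g(w)-w\|\le\eta$ for all $g\in\Sigma$. Viewing $B\rtimes G$ and $D$ as algebras of multipliers of $(B\otimes D)\rtimes G$, we put
\[
z(w)=\bigl(1+p(w-1)\bigr)\bigl(1+p_0(w^*-1)\bigr).
\]
\end{definition}

\begin{lemma}\label{lem-z}
If $w$ is almost invariant, then $z(w)$ is an invertible element of $1+M_k((B\otimes D)\rtimes G)$.
\end{lemma}

\begin{proof}
The element $z(w)-1=(p-p_0)(w-1)(1+p_0(w^*-1))$ is a matrix over the crossed product. Since $w$ commutes with $B$, we have $\|[a,w]\|\le\eta\|a\|_1$, and therefore $\|[p,w]\|\le1/4$. For $y=1+p(w-1)$ the elements
\[
y^*y=1-p+w^*pw\quad\text{and}\quad yy^*=1+(1-p)w^*p+pw(1-p)
\]
are thus within $1/2$ of $1$, so $y$ is invertible. The second factor of $z(w)$ is unitary.
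\end{proof}

The element $z(w)$ is continuous in $w$ and natural in $D$. If $D=E/E_0$ is a quotient of $G$-algebras, then $B\rtimes G$ and $D$ also act as multipliers of
\begin{equation}\label{eq-quotient}
\bigl((B\otimes E)\rtimes G\bigr)\big/\bigl((B\otimes E_0)\rtimes G\bigr),
\end{equation}
and the definition and the lemma apply to this algebra word for word.

Finally, let
\[
\chi(t)=\frac{t-i}{t+i}=1-\frac{2i}{t+i}.
\]
If $D=C_0(\R)$ with the trivial action, and $w(s)=\chi(\lambda s)$ with $\lambda>0$, then $[z(w)]$ is the image of $[p]-[p_0]$ under the Bott periodicity isomorphism.

\section{The Bott--Dirac Operator}

In this section and the next we fix a continuous affine isometric action
\[
gx=\rho(g)x+b(g)
\]
on $H$. We add an infinite-dimensional trivial summand to $H$ and then complexify, keeping the same cocycle $b$. The new space has an equivariant contraction onto the old one, so the hypothesis of Theorem~\ref{thm-vanishing} is preserved. Thus from now on $H$ is complex, and the inner products of the vectors $\rho(g)b(g')$ with one another are real. Fix an orthonormal basis $(\xi_j)$; the word \emph{diagonal} will refer to it.

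\begin{lemma}[Compare {\cite[Lemma 1.4]{Kas88}}]
There are diagonal finite rank operators $0\le u_k\le1$, with $u_{k+1}u_k=u_k$ and $u_k\to1$ strongly, such that
\[
\kappa(g)=\sum_{k\ge1}\Bigl(\|[u_k,\rho(g)]\|+\|(1-u_k)b(g^{-1})\|\Bigr)
\]
is bounded on compact subsets of $G$.
\end{lemma}

\begin{proof}
Let $\Sigma_k$ be increasing compact sets whose interiors cover $G$, and let $P_j$ be the projection onto the span of $\xi_1,\dots,\xi_j$. The functions $g\mapsto[P_j,\rho(g)]$ form a bounded sequence in $C(\Sigma_k,\Compacts(H))$. It tends to zero weakly at each point, and hence weakly. Also $(1-P_j)b(g^{-1})\to0$ uniformly on $\Sigma_k$. By Mazur's theorem there is a finite convex combination $u_k$ of the $P_j$, using only indices larger than those used for $u_{k-1}$, for which the $k$th term of the series is at most $2^{-k}$ on $\Sigma_k$.
\end{proof}

Define diagonal operators and finite-dimensional subspaces by
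\[
h_m=\sum_{k\le m}(1-u_k),\qquad h=\sum_{k\ge1}(1-u_k),\qquad V_m=\operatorname{range}(u_m).
\]
The eigenvalues of $h$ tend to infinity, the union of the $V_m$ is dense, and
\begin{equation}\label{eq-hm}
h_m=h\ \text{ on }V_m,\qquad h_m=m\ \text{ on }V_m^\perp .
\end{equation}

Let $\cF=\cF(H)=\Sym(H)\otimes\Lambda(H)$ be the tensor product of the symmetric and antisymmetric Fock spaces, with vacuum vector $\Omega$. Let $a_j$ be the annihilation operator of $\xi_j$ on $\Sym(H)$. On $\Lambda(H)$, let $\eps$ be the parity operator, let $e(x)$ be exterior multiplication by $x$, and let $c(x)=e(x)+e(x)^*$. Then $c(x)$ is real-linear in $x$, anticommutes with $\eps$, and has square $\|x\|^2$.

\begin{definition}
Let $T$ be a self-adjoint operator on $H$ that is bounded or diagonal. For $n\ge1$ put
\[
Q_n(T)=n^{-1/2}\sum_j\bigl(a_j\otimes e(T\xi_j)+a_j^*\otimes e(T\xi_j)^*\bigr).
\]
For $x\in H$, the \emph{Bott--Dirac operator} and its resolvent are the following functions of $s\in\R$:
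\[
\cD_n(T,x)(s)=s\eps+Q_n(T)-c(x),\qquad R_n(T,x)=\bigl(\cD_n(T,x)+i\bigr)^{-1}.
\]
Norms of such functions will be supremum norms.
\end{definition}

If $T$ is bounded, then $Q_n(T)$ is independent of the basis, and it is a direct sum of bounded operators, one in each total degree. If $T$ is diagonal, then it is a direct sum of finite matrices, and the span of the monomials in the $\xi_j$ is a core. In both cases it is self-adjoint, and the commutation relations give
\begin{equation}\label{eq-square}
Q_n(T)^2=n^{-1}d\Gamma(T^2),\qquad \cD_n(T,0)^2=s^2+Q_n(T)^2,
\end{equation}
where $d\Gamma$ denotes extension to $\cF$ as a derivation. In particular, if $T$ is diagonal with positive eigenvalues that tend to infinity, then $R_n(T,0)$, and hence every $R_n(T,x)$, belongs to
\[
\cK=C_0(\R,\Compacts(\cF)).
\]

Suppose that $Y$ is bounded, that $T$ and $T+Y$ are both bounded or both diagonal, and that both are at least $\lambda>0$. By \eqref{eq-square} we have $\|Q_n(Y)\psi\|\le\lambda^{-1}\|Y\|\,\|\cD_n(T,0)\psi\|$. Since $\|\cD_n(T,0)R_n(T,x)\|\le1+\|x\|$, the resolvent identity yields
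\begin{equation}\label{eq-perturb}
\|R_n(T+Y,x+y)-R_n(T,x)\|\le\lambda^{-1}\|Y\|(1+\|x\|)+\|y\| .
\end{equation}

Next we bring in the group. The Weyl unitaries $W(y)$ on $\Sym(H)$ depend strongly continuously on $y=\sum y_j\xi_j$. They satisfy $W(y)a_jW(y)^*=a_j-y_j$, and $W(y)W(y')=W(y+y')$ when $\langle y,y'\rangle$ is real. So if $\Gamma$ denotes the natural action of the unitary group of $H$ on $\cF$, then
\[
U_{n,t}(g)=W\bigl(t\sqrt n\,b(g)\bigr)\,\Gamma(\rho(g))\qquad(0\le t\le1)
\]
is a unitary representation of $G$, strongly continuous in $(t,g)$. If $T$ is bounded, positive and invertible, then the domain of $Q_n(T)$ is that of $d\Gamma(1)^{1/2}$, which these unitaries preserve. Writing $T^g=\rho(g)T\rho(g)^*$, we then have
\begin{equation}\label{eq-covariance}
U_{n,t}(g)\,\cD_n(T,x)\,U_{n,t}(g)^*=\cD_n\bigl(T^g,\ \rho(g)x+t\,T^gb(g)\bigr).
\end{equation}
It will be essential that the following estimate does not involve $m$.

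\begin{lemma}\label{lem-equivariance}
Let $T=\lambda(1+\theta h_m+\theta'h)$ with $\lambda>0$ and $\theta,\theta'\ge0$, and let $x'=\rho(g)x+t\lambda b(g)$. Then
\[
\bigl\|U_{n,t}(g)R_n(T,x)U_{n,t}(g)^*-R_n(T,x')\bigr\|\le(\theta+\theta')\,\kappa(g)\,\bigl(1+\|x'\|+t\lambda\bigr).
\]
\end{lemma}

\begin{proof}
First replace $h$ by $h_l$, so that $T$ is bounded. Since $\rho(g)^*b(g)=-b(g^{-1})$, both $\|T^g-T\|$ and $\|T^gb(g)-\lambda b(g)\|$ are at most $\lambda(\theta+\theta')\kappa(g)$. The estimate follows from \eqref{eq-covariance} and \eqref{eq-perturb}. As $l\to\infty$ the Bott--Dirac operators converge on the span of the monomials, which is a common core. So the resolvents converge strongly for each $s$, and the estimate passes to the limit.
\end{proof}

We end the section with the limit $n\to\infty$ on a finite-dimensional space $V=V_m$. For $v\in V$ let $\Pi_v$ be the projection onto the coherent state $W(\sqrt n\,v)\Omega\in\Sym(V)$. For a bounded continuous function $k\colon V\to\End(\Lambda V)$, put
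\[
\Op_n(k)=(n/\pi)^{\dim V}\int_V\Pi_v\otimes k(v)\,dv .
\]
This is anti-Wick quantization \cite{Fol89}. It is unital and completely positive, and it takes functions vanishing at infinity to compact operators on $\cF(V)$. A superscript $V$ will indicate operators formed on $\cF(V)$.

\begin{lemma}\label{lem-quantization}
Let $T$ be a diagonal operator on $V$ with eigenvalues $\lambda_j>0$, let $x\in V$ and $s\in\R$, and let $k(v)=(s\eps+c(Tv-x)+i)^{-1}$. Then
\[
\bigl\|\Op_n(k)-R_n^V(T,x)(s)\bigr\|\le n^{-1}\textstyle\sum_j\lambda_j^2 .
\]
\end{lemma}

\begin{proof}
Write $e_j=e(\xi_j)$ and $\partial_j=\partial/\partial v_j$. The coherent state is $e^{-n\|v\|^2/2}\exp(\sqrt n\sum v_ja_j^*)\Omega$, so
\[
n^{-1/2}a_j\Pi_v=v_j\Pi_v,\qquad n^{-1/2}a_j^*\Pi_v=(\bar v_j+n^{-1}\partial_j)\Pi_v .
\]
Since $c(Tv)=\sum\lambda_j(v_je_j+\bar v_je_j^*)$, integration by parts gives
\[
\bigl(\cD_n^V(T,x)(s)+i\bigr)\Op_n(k)=1-n^{-1}\Op_n\Bigl(\sum_j\lambda_je_j^*\,\partial_jk\Bigr).
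\]
This holds first when paired with polynomial vectors, and then as an operator identity because those vectors form a core. Now $\partial_jk=-\lambda_j\,ke_jk$ has norm at most $\lambda_j$. Multiply on the left by the resolvent.
\end{proof}

\section{Compression of the Bott Element}

Let $G$ act on $\prod_{n\ge1}\cK$, by conjugation with $U_{n,1}$ in the $n$th factor, and let $E_0=\bigoplus_n\cK$.

\begin{definition}
For $x\in H$ and $f\in C_0(\R)$, let $\beta_x(f)\in(\prod_n\cK)/E_0$ be the class of the sequence $f(\cD_n(1+h/n,x))$. Let $\cA$ be the $C^*$-algebra generated by all the $\beta_x(f)$, and let $E\subseteq\prod_n\cK$ be its preimage.
\end{definition}

The function $(t+i)^{-1}$ generates $C_0(\R)$. So \eqref{eq-perturb} shows that $\beta_x(f)$ is norm-continuous in $x$, and Lemma~\ref{lem-equivariance} shows that
\begin{equation}\label{eq-beta-equivariant}
g(\beta_x(f))=\beta_{gx}(f).
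\end{equation}
Moreover $g$ moves $R_n(1+h/n,x)$ by at most $\|gx-x\|+\kappa(g)(2+\|gx\|)/n$, and $G$ acts continuously on each single factor. Hence the action on $E$ is continuous, and $E$ and $\cA$ are separable $G$-algebras.

The algebra $\cA$ is a version of the Higson--Kasparov--Trout algebra of $H$. The next lemma contains all that we need about its structure. Let
\[
A_m=C_0\bigl(\R\times V_m,\End(\Lambda V_m)\bigr).
\]

\begin{lemma}\label{lem-alpha}
There are $*$-homomorphisms $\alpha_m\colon A_m\to\cA$, whose images increase and have dense union, with the following property. Let $x\in V_m$, $\lambda>0$, $\theta\ge0$ and $\mu=1+\theta m$. Then $\alpha_m$ takes the function
\begin{equation}\label{eq-symbol}
(s,v)\longmapsto\bigl(\lambda\mu s\eps+c(\lambda(1+\theta h)v-x)+i\bigr)^{-1}
\end{equation}
to the class of the sequence
\[
s\longmapsto R_n(T_n,x)(\lambda\mu s),\qquad T_n=\lambda(1+\theta h_m+\mu h/n).
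\]
In particular $\alpha_m\bigl(f(s\eps+c(v-x))\bigr)=\beta_x(f)$, and $\cA$ is nuclear.
\end{lemma}

\begin{proof}
Write $V=V_m$ and $\cF=\cF(V)\otimes\cF(V^\perp)$. For diagonal $T$ and $x\in V$,
\[
\cD_n(T,x)=\bigl(Q^V_n(T)-c(x)\bigr)\otimes1+\eps^V\otimes\cD^{V^\perp}_n(T,0).
\]
Define a $*$-homomorphism
\[
\psi_n\colon C_0(\R)\otimes\Compacts(\cF(V))\longrightarrow\cK,\qquad f\otimes k\longmapsto k\otimes f\bigl(\cD_n^{V^\perp}(1+h/n,0)\bigr).
\]
Its effect is to substitute the self-adjoint operator $\cD_n^{V^\perp}(1+h/n,0)$ for the variable $s$. The sequence $\psi_n\circ(\mathrm{id}\otimes\Op_n)$ defines a completely positive contraction $\alpha_m\colon A_m\to(\prod_n\cK)/E_0$.

By Lemma~\ref{lem-quantization}, $\alpha_m$ takes \eqref{eq-symbol} to the class of $s\mapsto R_n(T_n',x)(\lambda\mu s)$, where $T_n'$ is $\lambda(1+\theta h)$ on $V$ and $\lambda\mu(1+h/n)$ on $V^\perp$. By \eqref{eq-hm}, the difference $T_n-T_n'$ is $\lambda\mu h/n$ on $V$ and zero on $V^\perp$. Its norm tends to zero, so by \eqref{eq-perturb} we may replace $T_n'$ with $T_n$.

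In particular $\alpha_m$ takes $r_x=(s\eps+c(v-x)+i)^{-1}$ to $\beta_x((t+i)^{-1})$. Both elements satisfy $r^*r=rr^*=(r^*-r)/2i$, so $r_x$ lies in the multiplicative domain of $\alpha_m$. It remains to check that the $r_x$, for $x\in V$, generate $A_m$. For then $\alpha_m$ is a $*$-homomorphism onto the algebra generated by the $\beta_x(f)$ with $x\in V$.

The algebra generated by the $r_x$ contains $r_x^*r_x=(1+s^2+\|v-x\|^2)^{-1}$. By the Stone--Weierstrass theorem it contains every scalar $C_0$-function that is even in $s$. Let $\varphi$ range over such functions with compact support. Multiplying $r_x+r_x^*$ by a function of this kind, we obtain $\varphi\cdot(s\eps+c(v-x))$. Taking differences we obtain $\varphi\, c(x)$ for all $x\in V$, and hence $\varphi\End(\Lambda V)$. From these we obtain $\varphi\, c(v)$, then $\varphi s\eps$, and finally $\varphi s\End(\Lambda V)$. These functions span a dense subspace of $A_m$.
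\end{proof}

\begin{definition}
For $x\in H$ and $r>0$, let $Z(x,r)$ be the set of all $\beta_x(f)$ with $f\in C_0(-r,r)$ even, and let $J(x,r)$ be the ideal that it generates in $\cA$.
\end{definition}

\begin{lemma}\label{lem-balls}
The algebra $Z(x,r)$ is central in $\cA$, and $g(Z(x,r))=Z(gx,r)$. If $\|x-y\|\ge2r$, then $Z(x,r)Z(y,r)=0$.
\end{lemma}

\begin{proof}
If $f$ is even and $x\in V_m$, then $\beta_x(f)$ is the image under $\alpha_m$ of the scalar function $f(\sqrt{s^2+\|v-x\|^2})$. So it commutes with $\beta_y(f')$ for all $y\in V_m$ and all $f'$. If in addition $f$ and $f'$ are even and supported in $[-r',r']$, and $\|x-y\|>2r'$, then $\beta_x(f)\beta_y(f')=0$. Both statements extend to all $x,y\in H$ by continuity, and we may let $r'$ increase to $r$. Equivariance is \eqref{eq-beta-equivariant}.
\end{proof}

We think of $J(x,r)$ as the part of $\cA$ that lies over the ball of radius $r$ about $x$. The \emph{Bott element} at scale $\lambda>0$ is the class in $1+\cA$ of the sequence of unitaries
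\begin{equation}\label{eq-bott}
w^{(n)}=\chi\bigl(\lambda\,\cD_n(1+h/n,0)\bigr)\in1+\cK .
\end{equation}
It is spread over a ball of radius about $1/\lambda$. We now show that it can be moved, up to a small error, into finitely many members of any given cover by balls.

\begin{theorem}\label{thm-compress}
Suppose given a cover of $H$ by open balls with centers in $\bigcup_mV_m$, a compact set $\Sigma\subseteq G$ and a number $\eta>0$. For every sufficiently small $\lambda>0$ there is a norm-continuous path of unitaries $w_\theta\in1+\cA$, $0\le\theta\le\lambda$, such that:
\begin{enumerate}[\rm (i)]
\item $w_0$ is the Bott element at scale $\lambda$;
\item $\|g(w_\theta)-w_\theta\|\le\eta$ for all $g\in\Sigma$ and all $\theta$; and
\item there are finitely many balls in the cover, with centers $x_j$ and radii $r_j$, such that $w_\lambda-1$ is within $1/5$ of the ideal $\sum_jJ(x_j,r_j)$.
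\end{enumerate}
\end{theorem}

\begin{proof}
For an integer $m$ to be chosen last, define
\[
w_\theta=\alpha_m\Bigl(\chi\bigl(\lambda(1+\theta m)s\eps+\lambda\,c((1+\theta h)v)\bigr)\Bigr),
\]
where $\alpha_m$ is extended unitally. This path is norm-continuous, and (i) holds by Lemma~\ref{lem-alpha}. Combine that lemma with Lemma~\ref{lem-equivariance}, in which $\theta'=\mu/n\to0$, and with \eqref{eq-perturb}. The result is
\[
\|g(w_\theta)-w_\theta\|\le2\theta\kappa(g)\bigl(1+\lambda\|b(g)\|+\lambda\bigr)+2\lambda\|b(g)\| .
\]
So (ii) holds for all small $\lambda$, whatever the value of $m$. Fix such a $\lambda$.

Since $h$ has compact resolvent, the ellipsoid
\[
\Delta=\{\,v\in\operatorname{dom}(h):\lambda\|(1+\lambda h)v\|\le10\,\}
\]
is compact. Choose finitely many of the given balls that cover it. The open set
\[
O=\bigcup_j\{\,(s,v)\in\R\times H:s^2+\|v-x_j\|^2<r_j^2\,\}
\]
contains $[-\sigma,\sigma]\times\Delta$ for some $\sigma>0$. Now choose $m$ so large that every $x_j$ lies in $V_m$ and $\lambda(1+\lambda m)\sigma\ge10$.

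When $\theta=\lambda$, the operator to which $\chi$ is applied has square
\[
\lambda^2(1+\lambda m)^2s^2+\lambda^2\|(1+\lambda h)v\|^2,
\]
and this is at least $100$ outside $O$. So $w_\lambda-1$ is the image of a function whose norm outside $O$ is at most $1/5$. The functions in $A_m$ that vanish outside $O$ form the ideal generated by the $f(\sqrt{s^2+\|v-x_j\|^2})$, with $f\in C_0(-r_j,r_j)$ even, and $\alpha_m$ maps that ideal into $\sum_jJ(x_j,r_j)$. This proves (iii).
\end{proof}

\section{Proofs of the Main Results}

We first prove Theorem~\ref{thm-vanishing}. For a $G$-invariant ideal $J\subseteq\cA$, with preimage $E_J\subseteq E$, define
\[
\cC(J)=\bigl((B\otimes E_J)\rtimes G\bigr)\big/\bigl((B\otimes E_0)\rtimes G\bigr).
\]
If $G$ is not exact this may differ from $(B\otimes J)\rtimes G$, and we shall not identify the two. The algebra $\cA$ acts on $\cC(\cA)$ by multipliers, and $\cC(J)$ is the ideal obtained as the closed span of $J\,\cC(\cA)$. Using approximate units one sees that
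\begin{equation}\label{eq-lattice}
\cC(J+J')=\cC(J)+\cC(J'),\qquad \cC(J\cap J')=\cC(J)\cap\cC(J').
\end{equation}
For a subgroup $L$, let $J_L(x,r)$ be the closure of $\sum_{g\in L}J(gx,r)$.

\begin{lemma}\label{lem-local}
Suppose that $S(x_j,2r_j)$ is $B$-negligible for $j=1,\dots,l$. Then $K_*(\cC(J))=0$ for every $G$-invariant ideal $J\subseteq\sum_jJ_G(x_j,r_j)$.
\end{lemma}

\begin{proof}
The ideal $J$ is the sum of its intersections with $J_G(x_1,r_1)$ and with $\sum_{j>1}J_G(x_j,r_j)$. By \eqref{eq-lattice}, the Mayer--Vietoris sequence and induction, we may assume that $l=1$, and we drop the index. There are two cases, as in Definition~\ref{def-negligible}.

(a) Suppose that $S(x,2r)$ lies in an open subgroup $L$ as in that definition. Put $I=J\cap J_L(x,r)$, and let $E_I$ be its preimage in $E$. The translates of $I$ span a dense subspace of $J$, and $I\cdot g(I)=0$ for $g\notin L$ by Lemma~\ref{lem-balls}. By hypothesis and the six-term exact sequence, the algebra
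\[
\cC_L=\bigl((B\otimes E_I)\rtimes L\bigr)\big/\bigl((B\otimes E_0)\rtimes L\bigr)
\]
has zero $K$-theory.

Because $L$ is open, $(B\otimes E_I)\rtimes L$ is a subalgebra of $(B\otimes E_J)\rtimes G$. In either algebra, the ideal associated with $E_0$ consists of the elements that are limits of their truncations to the first $n$ factors of $\prod\cK$. Hence $\cC_L$ is a subalgebra of $\cC(J)$. Since $I\cdot g(I)=0$ for $g\notin L$, it is the closed span of $I\,\cC(J)\,I$, so it is hereditary. The ideal that it generates is invariant under conjugation by the canonical unitaries of $G$. That ideal therefore contains $g(I)\,\cC(J)$ for every $g$, and so it is all of $\cC(J)$. Thus $\cC(J)$ is Morita equivalent to $\cC_L$.

(b) Suppose that condition (b) holds. Let $C_0(U)$ be the central subalgebra of $\cA$ generated by the $Z(gx,r)$, $g\in G$, and let $U_0\subseteq U$ be the open set on which some element of $Z(x,r)$ is nonzero. The translates of $U_0$ cover $U$, and $gU_0$ meets $U_0$ only if $g$ lies in the relatively compact set $S(x,2r)$. So $U$ is a proper $G$-space and $J$ is a proper $G$-algebra. Since $J$ is nuclear, $(B\otimes E_J)/(B\otimes E_0)=B\otimes J$. So $\cC(J)$ lies between the maximal and reduced crossed products of $B\otimes J$. These coincide, and their $K$-theory is zero by hypothesis.
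\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-vanishing}]
The hypothesis passes to the suspension of $B$, so it suffices to show that each class $[p]-[p_0]\in K_0(B\rtimes G)$ is zero. Let $\Sigma$ and $\eta$ be as in \eqref{eq-sigma-eta}. Observe that
\begin{equation}\label{eq-nearby}
\|x'-x\|<\delta/4\quad\Longrightarrow\quad S(x',\delta/2)\subseteq S(x,\delta).
\end{equation}
So $H$ is covered by those open balls, with center $x'\in\bigcup V_m$ and radius $r$, for which $S(x',2r)$ is $B$-negligible. Apply Theorem~\ref{thm-compress} to this cover, taking $\lambda$ so small that also $2\lambda\|b(g)\|\le\eta/2$ on $\Sigma$. Put $J=\sum_jJ_G(x_j,r_j)$.

\smallskip
\emph{The product with the Bott element is zero.} The algebra $\cC(\cA)$ has the form \eqref{eq-quotient}, so the $z(w_\theta)$ form a path of invertible matrices over $\cC(\cA)^+$. Modulo $\cC(J)$ we have $\|z(w_\lambda)-1\|\le(6/5)^2-1<1$. Hence $[z(w_0)]$ comes from $K_1(\cC(J))$, and it is zero by Lemma~\ref{lem-local}.

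Write $\cK_{n,t}$ for $\cK$ with the action $\operatorname{Ad}U_{n,t}$. By Lemma~\ref{lem-equivariance} and \eqref{eq-perturb}, the unitary \eqref{eq-bott} satisfies
\[
\|g(w^{(n)})-w^{(n)}\|\le2n^{-1}\kappa(g)\bigl(1+\lambda\|b(g)\|+\lambda\bigr)+2\lambda\|b(g)\|
\]
in $\cK_{n,t}$, for every $t$. The right side is at most $\eta$ on $\Sigma$ when $n$ is large. The coordinate projections of $E$ induce a $*$-homomorphism
\[
\cC(\cA)\longrightarrow\prod_n\bigl((B\otimes\cK_{n,1})\rtimes G\bigr)\Big/\bigoplus_n\bigl((B\otimes\cK_{n,1})\rtimes G\bigr),
\]
which takes $z(w_0)$ to the class of the sequence $z(w^{(n)})$. After stabilization, $z(w_0)$ is a finite product of exponentials. Lifting the exponents, we find that
\begin{equation}\label{eq-zero}
[z(w^{(n)})]=0\quad\text{in }K_1\bigl((B\otimes\cK_{n,t})\rtimes G\bigr)
\end{equation}
for $t=1$ and all large $n$. Fix one such $n$.

\smallskip
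\emph{The product with the Bott element determines the class.} The $\cK_{n,t}$ are the fibers of the $G$-algebra $C([0,1],\cK)$, over which $w^{(n)}$ defines a constant, almost invariant unitary. The action is implemented by a unitary representation, so
\[
\bigl(B\otimes C([0,1],\cK)\bigr)\rtimes G\cong(B\rtimes G)\otimes C([0,1],\cK),
\]
and evaluation at any $t$ is an isomorphism in $K$-theory. Hence \eqref{eq-zero} holds for $t=0$.

In $1+\cK_{n,0}$ consider the unitaries
\[
w'_\nu(s)=\chi\bigl(\lambda s\eps+\nu\,Q_n(1+h/n)\bigr),\qquad\lambda\le\nu<\infty .
\]
They form a norm-continuous path that starts at $w^{(n)}$. By Lemma~\ref{lem-equivariance} with $t=0$, an element $g$ moves each of them by at most $2\kappa(g)/n$, so they are almost invariant. The operator $Q_n(1+h/n)$ kills $\Omega$, and its square is at least $1/n$ on $\Omega^\perp$. Therefore as $\nu\to\infty$ the path converges in norm to
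\[
w'_\infty(s)=1+(\chi(\lambda s)-1)P_\Omega ,
\]
where $P_\Omega$ is the projection onto the invariant vector $\Omega$. Thus $[z(w'_\infty)]=0$.

The equivariant map $f\mapsto fP_\Omega$ from $C_0(\R)$ to $\cK_{n,0}$ induces the corner inclusion of $(B\rtimes G)\otimes C_0(\R)$ into $(B\rtimes G)\otimes\cK$, which is an isomorphism in $K$-theory. It takes $z(\chi(\lambda s))$ to $z(w'_\infty)$. By Bott periodicity, $[p]-[p_0]=0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \eqref{eq-nearby} and the separability of $H$, countably many members $L_j$ of $\cL$ suffice to verify the hypothesis. Let $Y=\bigsqcup_jG/L_j$, a countable discrete $G$-set. The representation of $c_0(Y)$ on $\ell^2(Y)$ defines a morphism $c_0(Y)\to\C$ in $KK^G$. Complete it to an exact triangle
\begin{equation}\label{eq-triangle}
c_0(Y)\longrightarrow\C\stackrel{q}{\longrightarrow}C ,
\end{equation}
and let $M$ be the homotopy colimit of the sequence $\C\to C\to C^{\otimes2}\to\cdots$ whose maps are $\mathrm{id}\otimes q$. Over $L_j$ the first arrow of \eqref{eq-triangle} has a section, since $L_j$ fixes a point of $Y$. So $q$ restricts to zero, and $M\cong0$ in $KK^{L_j}$.

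Put $B=A\otimes N\otimes M$. Each $L_j$ is $B$-negligible by what we have just seen. Each relatively compact set is $B$-negligible by Theorems~\ref{thm-MN} and~\ref{thm-proper}, because $A\otimes M\otimes D$ is proper when $D$ is. So if we write
\[
\Phi(D)=K_*\bigl((A\otimes N\otimes D)\rtimes G\bigr),
\]
then Theorem~\ref{thm-vanishing} gives $\Phi(M)=0$.

For $k\ge1$ the stabilizers in $Y^k$ belong to $\cL$. So $\Phi(c_0(Y^k))$ is a direct sum of groups $K_*((A\otimes N)\rtimes L)$ with $L\in\cL$, and these vanish. Tensor \eqref{eq-triangle} with $c_0(Y^k)\otimes C^{\otimes n}$. By induction on $n$ we find that $\Phi(c_0(Y^k)\otimes C^{\otimes n})=0$ for all $k\ge1$. The case $k=0$ then shows that each map $\Phi(C^{\otimes n})\to\Phi(C^{\otimes(n+1)})$ is an isomorphism. Hence $\Phi(\C)\cong\Phi(M)=0$, and $G$ satisfies the conjecture for $A$.
\end{proof}

Let us turn to cubical spaces. What distinguishes them from spaces with measured walls is that their cocycles take integer values.

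\begin{lemma}\label{lem-round}
Let $Y$ be a countable $G$-set, and let $G$ act on the real space $\ell^2(Y)$ by $gx=\rho(g)x+b(g)$, where $\rho$ is the permutation representation and each $b(g)$ is integer-valued. For every $x$ there are $\delta>0$ and an integer-valued $\hat x\in\ell^2(Y)$ that is fixed by all elements of $S(x,\delta)$.
\end{lemma}

\begin{proof}
The values of $x$ accumulate at most at zero. So there are $\theta\in(0,1)$ and $\delta>0$ such that every $x(y)+\theta$ is at distance at least $\delta$ from $\Z$. The coordinatewise rounding map $x'\mapsto\lfloor x'+\theta\rfloor$ takes $\ell^2(Y)$ to finitely supported functions, commutes with the action, and is constant on the open ball of radius $\delta$ about $x$. Let $\hat x$ be its value there.
\end{proof}

A subset $Y_0$ of a $G$-set is \emph{commensurated} if $gY_0\mathbin{\triangle}Y_0$ is finite for all $g$. A subgroup \emph{transfixes} $Y_0$ if it preserves a set whose symmetric difference with $Y_0$ is finite.

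\begin{lemma}\label{lem-transfix}
Let $Y_0$ be a commensurated subset of a $G$-set, and assume that the stabilizers of $Y_0$ and of all points are open. Then $G$ has a continuous affine isometric action on a separable Hilbert space such that for every $x$ some $S(x,\delta)$ lies in a subgroup that transfixes $Y_0$.
\end{lemma}

\begin{proof}
The cocycle $b(g)=1_{gY_0}-1_{Y_0}$ is locally constant. Open subgroups have countable index, so the supports of the $b(g)$ lie in a countable invariant set $Y$. Apply Lemma~\ref{lem-round}. The stabilizer of $\hat x$ preserves the function $1_{Y_0}+\hat x$, and hence the set on which that function is positive. This set differs finitely from $Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Fix a vertex $P$, and in the $G$-set of all half-spaces let $Y_0$ consist of those that contain $P$. The cardinality of $gY_0\mathbin{\triangle}Y_0$ is twice the edge-path distance from $P$ to $gP$. So $Y_0$ is commensurated, and a subgroup that transfixes it has bounded orbits. A group with bounded orbits on a $\CAT(0)$-cubical space, of any dimension, stabilizes a cube \cite{Ger98}, \cite[Section 11]{Rol98}. By Lemma~\ref{lem-transfix}, Theorem~B applies with $\cL$ the family of finite intersections of cube stabilizers. This proves (ii). Both directions of (i) follow, since the conjecture with coefficients passes to open subgroups.
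\end{proof}

\section{Applications and a Counterexample}

In this section we shall use the fact that countable subgroups of $GL(2,\C)$ are a-T-menable \cite{GHW05}. We shall also use that, among countable groups, a-T-menability holds for amenable groups, passes to subgroups, finite products and finite index overgroups, and is unaffected by finite normal subgroups \cite{CCJJV01}.

\begin{proof}[Proof of Corollary C]
(i) Piecewise projective transformations have finitely many pieces, and two are identified if they agree off a finite set. Cornulier shows that the group of all of them acts on a set that contains the circle as a commensurated subset. He also shows that a subgroup that transfixes the circle embeds in the automorphism group of a finitely-charted, projectively modeled curve. Such an automorphism group is virtually a finite product of metabelian groups and finite covers of $PSL(2,\R)$. See \cite[Section 2, and the discussion after Theorem 1.6]{Cor21}. So countable transfixing subgroups are a-T-menable. Now apply Lemma~\ref{lem-transfix} and Theorem~B, with $\cL$ the family of all a-T-menable subgroups of the given group.

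(ii) We use the geometric form of the Magnus embedding \cite{Mag39}. Let $Y$ be the set of edges in the Cayley graph of $F/R$ with respect to a basis of $F$. For $g\in F$ let $b(g)$ be the integral $1$-chain of the path that starts at the identity and is labeled by $g$. This is a cocycle. Its restriction to $R$ is the Hurewicz map of the graph, whose kernel is $[R,R]$. So $F/[R,R]$ acts on $\ell^2(Y)$ as in Lemma~\ref{lem-round}.

Suppose that $g$ fixes an integer-valued $\hat x$, and let $\bar g$ be its image in $F/R$. Since $\partial b(g)=\delta_{\bar g}-\delta_1$, the finitely supported integral $0$-chain $\partial\hat x+\delta_1$ is invariant under $\bar g$. Its coefficients sum to $1$, while the size of each orbit of $\bar g$ on vertices is the order of $\bar g$. Hence $\bar g=1$. Then $g$ acts by translation by $b(g)$, so $b(g)=0$ and $g\in[R,R]$. By Lemma~\ref{lem-round}, for each $x$ we have $S(x,\delta)=\{1\}$ in $F/[R,R]$ for some $\delta$. So Theorem~B applies with $\cL$ empty.
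\end{proof}

\begin{remark}
The conjecture with coefficients passes from a quotient by an a-T-menable normal subgroup to the whole group \cite[Corollary 3.14]{CE01}. This is sometimes quoted as an equivalence, but free groups and \cite{HLS02} show that the converse is false. By Corollary~C the converse fails even for abelian kernels.
\end{remark}

For Theorem~D we shall use an irreducible lattice in the product of an a-T-menable group and a group with property~(T). The idea of testing a-T-menability on such lattices is taken from Cornulier \cite{Cor06}.

\begin{proof}[Proof of Theorem D]
Consider the quadratic form
\[
q=x_1^2+x_2^2+x_3^2+x_4^2-\sqrt2\,x_5^2 .
\]
Let $G_1\cong SO_0(4,1)$ be the identity component of $SO(q,\R)$, and put
\[
G_2=SO\bigl(q,\Q_3(\sqrt2)\bigr),\qquad G=G_1\cap SO\bigl(q,\Z[\sqrt2,1/3]\bigr).
\]
The prime $3$ is inert in $\Q(\sqrt2)$ and the Galois conjugate of $q$ is definite, so $G$ is a cocompact lattice in $G_1\times G_2$ \cite[Section I.3.2]{Mar91}. The residue field of $\Q_3(\sqrt2)$ has nine elements, so $-1$ is a square in $\Q_3(\sqrt2)$, and $q$ has Witt index two there. Hence $G_2$ is noncompact and has property~(T) \cite[Theorem 1.6.1]{BHV08}.

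The group $G$ is dense in $G_1$. Indeed, it contains the lattice $G_1\cap SO(q,\Z[\sqrt2])$, which is Zariski dense, so the Lie algebra of its closure is an ideal. That ideal is nonzero because $G$ contains a rotation of infinite order, with cosine $1/3$ and sine $2\sqrt2/3$.

The measured walls of hyperbolic $4$-space give a metrically proper action of the Lie group $G_1$ on a Hilbert space \cite{CMV04}. Restrict it to $G$. Each point stabilizer is conjugate to a countable subgroup of $SO(4)$. Since $SO(4)$ is doubly covered by $SU(2)\times SU(2)$, the stabilizers are a-T-menable.

Let $e\in C^*_{\max}(G_2)$ be the Kazhdan projection, which acts in every unitary representation as the projection onto the invariant vectors. The space $X=(G_1\times G_2)/G$ is compact, so Green's imprimitivity theorem provides a $*$-homomorphism
\begin{multline*}
\varphi\colon C^*_{\max}(G_1)\xrightarrow{\,a\mapsto a\otimes e\,}C^*_{\max}(G_1\times G_2)\\
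\longrightarrow C(X)\rtimes_{\max}(G_1\times G_2)\cong C^*_{\max}(G)\otimes\Compacts .
\end{multline*}
Composing $\varphi$ with a unitary representation $\sigma$ of $G$ gives, up to a zero summand, the representation of $G_1$ on the $G_2$-invariant vectors of $\Ind_G^{G_1\times G_2}\sigma$. If $\sigma$ is the regular representation then so is the induced one, and it has no nonzero $G_2$-invariant vectors. Thus $\varphi$ becomes zero in $C^*_r(G)\otimes\Compacts$. If $\sigma$ is trivial then, by the density of $G$ in $G_1$, the invariant vectors are the constants, and we obtain the trivial representation of $G_1$.

Let $y\in K_0(C^*_{\max}(G_1))$ be the equivariant index of the de Rham operator $d+d^*$ on $G_1/SO(4)$, graded by the parity of forms. Its image under the trivial representation is the index of an odd operator on the space $(\Lambda^*\C^4)^{SO(4)}=\Lambda^0\oplus\Lambda^4$ of invariant forms, which is $2$. So $\varphi_*(y)\in K_0(C^*_{\max}(G))$ is mapped to $2$ by the trivial representation of $G$, and to zero in $K_0(C_r^*(G))$.

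Finally, the reduced assembly map is injective for the linear group $G$ \cite{GHW05}, and it factors through the maximal one. Therefore $\varphi_*(y)$ is not in the image of the maximal assembly map.
\end{proof}

\end{document}
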